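# The failure of SCH at $\aleph_\omega$ implies weak square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}>\aleph_{\omega+1}$, then $\square^*_{\aleph_\omega}$ holds, so there is a special $\aleph_{\omega+1}$-Aronszajn tree. This answers a question of Woodin. The same implication holds at $\aleph_{\omega_1}$ and at every singular cardinal below $\aleph_{\omega^2}$. Hence the consistency results of Gitik–Sharon and Sinapova at $\aleph_{\omega^2}$ are optimal.

## 1. Introduction

Let $\kappa$ be singular. The weak square principle $\square^*_\kappa$ asserts that there is a sequence $\langle\mathcal C_\alpha:\alpha<\kappa^+\text{ limit}\rangle$ such that:

- $\mathcal C_\alpha$ is a nonempty family of at most $\kappa$ clubs in $\alpha$, each of order type less than $\kappa$;
- if $C\in\mathcal C_\alpha$ and $\beta<\alpha$ is a limit point of $C$, then $C\cap\beta\in\mathcal C_\beta$.

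Allowing order type $\kappa$ gives an equivalent principle. By a theorem of Jensen, $\square^*_\kappa$ is equivalent to the existence of a special $\kappa^+$-Aronszajn tree. It implies the approachability property $\mathrm{AP}_\kappa$, which in turn implies that every scale of length $\kappa^+$ at $\kappa$ is good. See [CFM, E]. We say that *SCH fails at $\kappa$* if $\kappa$ is a singular strong limit and $2^\kappa>\kappa^+$.

Magidor [M] showed from large cardinals that SCH can fail at $\aleph_\omega$. In the 1980s Woodin asked whether this failure implies $\square^*_{\aleph_\omega}$, or at least the existence of an $\aleph_{\omega+1}$-Aronszajn tree. See [F, GS, N], and [JP, §5] for a recent discussion.

### Previous results

In ZFC, Shelah showed that the failure of SCH at $\aleph_\omega$ gives a better scale on some product of $\aleph_n$'s [Sh, E]. The other main results are consistency results, relative to large cardinals.

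- Gitik and Sharon [GS] showed that SCH and approachability can fail together at $\aleph_{\omega^2}$. Sinapova [Si1] obtained both failures at a cardinal of uncountable cofinality.
- Neeman [N] combined the failure of SCH at a large $\kappa$ with the tree property at $\kappa^+$. Sinapova [Si2] did so for $\kappa=\aleph_{\omega^2}$.
- At $\aleph_\omega$, the failure of SCH is compatible with the failure of $\square_{\aleph_\omega,\aleph_n}$ for all $n$ [SU]. It is also compatible with stationary reflection at $\aleph_{\omega+1}$ [PRS, BHU]. The reflection result for $\aleph_{\omega_1}$ is in [BS].
- Poveda and Thei obtained the failure of versions of SCH and approachability at $\aleph_\omega$ in a model without the axiom of choice. See [ST, §9].

### New results

All results below are theorems of ZFC.

**Theorem A.** *If SCH fails at $\aleph_\omega$, then $\square^*_{\aleph_\omega}$ holds. In particular, $\mathrm{AP}_{\aleph_\omega}$ holds and the tree property fails at $\aleph_{\omega+1}$.*

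**Theorem B.** *Let $\theta$ be an infinite regular cardinal and $\alpha$ an ordinal. If SCH fails at $\kappa=\aleph_{\alpha+\theta}$, then $\square^*_\kappa$ holds.*

Theorem B covers $\aleph_{\omega_1}$ and every singular cardinal below $\aleph_{\omega^2}$. So $\aleph_{\omega^2}$ cannot be lowered in [GS] or [Si2]. Both theorems are instances of a compactness theorem.

**Theorem C.** *Suppose that SCH fails at $\kappa$, where $\kappa<\aleph_\kappa$ and $\operatorname{cf}\kappa=\theta$. Suppose that $\sigma^\theta=\sigma^+$ and $\square^*_\sigma$ hold for all sufficiently large cardinals $\sigma<\kappa$ of cofinality $\theta$. Then $\square^*_\kappa$ holds.*

Levine [L] proved a different compactness theorem for weak square, for uncountable cofinality and under a good scale hypothesis.

**Corollary D.** *If $\kappa<\aleph_{\omega^2}$ is a singular strong limit, then there is a special Aronszajn tree on $\kappa^+$ or on $\kappa^{++}$. In particular, if the tree property holds at both $\aleph_{\omega+1}$ and $\aleph_{\omega+2}$, then $\aleph_\omega$ is not a strong limit.*

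*Proof.* If $2^\kappa>\kappa^+$, apply Theorem B. Otherwise apply, with $\mu=\kappa^+$, Specker's theorem [Sp] that $\mu^{<\mu}=\mu$ gives a special $\mu^+$-Aronszajn tree. ∎

The bound in Corollary D is sharp. In Unger's model [U], $\aleph_{\omega^2}$ is a strong limit and no regular cardinal in $[\aleph_2,\aleph_{\omega^2+3}]$ carries a special Aronszajn tree.

### The method

Our construction has a parallel in Hayut's treatment [H] of the Bukovský–Dehornoy phenomenon. There a Prikry-type extension is studied through an iteration $j_{n,\omega}:M_n\to M_\omega$. An object is pulled back to each finite stage $M_n$ and analysed there. It is then recovered, because every ordinal lies in the range of $j_{n,\omega}$ for almost all $n$.

We show that a local form of such a system exists in every model where SCH fails at $\aleph_\omega$, however that model was obtained. Section 3 constructs maps $\pi_n$, which play the role of $j_{n,\omega}^{-1}$. It also constructs, for each small set $z$, sets $R^z_n$ which play the role of $z\cap\operatorname{ran}j_{n,\omega}$. No elementary embeddings are needed.

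In Section 4 we find sets $B_n$ at the finite stages, of minimal size, which still detect unboundedness in $\kappa^+$. When $\kappa=\aleph_\omega$, the cardinals $|B_n|$ are eventually regular and uncountable, so countable subsets of $B_n$ are bounded. Section 5 turns this into a weak square sequence. At $\aleph_{\omega^2}$ the cardinals $|B_n|$ can have countable cofinality, which accounts for the difference between the two cardinals.

Some ingredients of Section 3 are classical. Covering matrices and the stabilization of their traces on small sets come from work of Shelah and Viale [E, V]. Dominating $\kappa^+$ many suprema at each step is the device behind Shelah's construction of better scales [Sh, Ch. II].

## 2. Conventions and the input from pcf theory

Throughout, $\kappa$ is a singular strong limit, $\theta=\operatorname{cf}\kappa$, and $\lambda=\kappa^+$. A reader interested only in Theorem A may take $\theta=\omega$ and skip Section 6.

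A set is *small* if it has size less than $\kappa$. The letters $m,n$ range over ordinals below $\theta$. *Almost all $n$* means all sufficiently large $n<\theta$. For a set of ordinals $X$, we write $\operatorname{cl}(X)$ for its closure and $\operatorname{acc}(X)$ for the set of its limit points below $\sup X$.

We often use the fact that a function on $\lambda$ with at most $\kappa$ values is constant on an unbounded set.

The failure of SCH enters only through the following statement.

> **(D)** There is an increasing sequence $\langle\mu_n:n<\theta\rangle$ of regular cardinals above $\theta$, cofinal in $\kappa$, with the following property. For every $F\subseteq\prod_n\mu_n$ of size at most $\lambda$, there is $g\in\prod_n\mu_n$ such that each $f\in F$ satisfies $f(n)<g(n)$ for almost all $n$.

We recall three theorems of Shelah; see [Sh] or [AM, §§3–5]. Let $\nu<\kappa$ be an infinite cardinal. Let $a$ be the set of regular cardinals in $(\nu,\kappa)$, and suppose that $|a|\le\nu$. For a cardinal $\chi$, put $J_{<\chi}=\{b\subseteq a:\operatorname{pcf}(b)\subseteq\chi\}$. Then:

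1. $\max\operatorname{pcf}(a)=\operatorname{cf}([\kappa]^\nu,\subseteq)$.
2. $\prod a/J_{<\chi}$ is $\chi$-directed.
3. The ideal $J_{<\chi^+}$ is generated by $J_{<\chi}$ together with a single set.

**Lemma 1.** *If $\kappa<\aleph_\kappa$ and $2^\kappa>\lambda$, then (D) holds.*

*Proof.* There are fewer than $\kappa$ cardinals below $\kappa$, so we can choose $\nu\ge\theta$ and $a$ as above. We have
$$2^\kappa=\kappa^\theta\le\operatorname{cf}([\kappa]^\nu,\subseteq)\cdot2^\nu .$$
By (1), $\max\operatorname{pcf}(a)>\lambda$. Thus $a\notin J_{<\lambda^+}$.

The ideal $J_{<\lambda}$ consists exactly of the bounded subsets of $a$. Indeed, the product of a bounded subset is small, while the pcf of an unbounded subset contains a cardinal above $\kappa$.

By (3), let $b$ generate $J_{<\lambda^+}$ over the bounded ideal. Then $a\setminus b$ is unbounded, and $J_{<\lambda^+}$ restricted to $a\setminus b$ is the bounded ideal. By (2), any cofinal subset of $a\setminus b$ of order type $\theta$ witnesses (D). ∎

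In Sections 3–5 we assume (D) and fix $\langle\mu_n:n<\theta\rangle$. Put $\kappa_n=\max(\theta,\sup_{m<n}\mu_m)$. The cardinals $\kappa_n$ are nondecreasing and cofinal in $\kappa$, and $\kappa_n<\mu_n$.

## 3. A local direct system

Fix sets $D(j,n)\subseteq j$, for $j<\lambda$ and $n<\theta$, such that:

- $|D(j,n)|\le\kappa_n$;
- the sets $D(j,n)$ increase with $n$ and have union $j$;
- if $i<j$, then $D(i,n)\subseteq D(j,n)$ for almost all $n$.

These are built by recursion on $j$. Write $j$ as an increasing union of sets $Z_n$ with $|Z_n|\le\kappa_n$, and put $D(j,n)=Z_n\cup\bigcup_{i\in Z_n}D(i,n)$.

For $\gamma<\lambda$, let
$$I_\gamma=\{x\subseteq\lambda: x\subseteq D(\gamma,m)\text{ for some }m\}.$$
These families have the following properties.

- **(I1)** If $\beta\le\gamma$, then $I_\beta\subseteq I_\gamma$.
- **(I2)** $I_\gamma$ is closed under subsets and under unions of fewer than $\theta$ sets.
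- **(I3)** If $x\subseteq\lambda$ is not in $I_\gamma$, then some subset of $x$ of size at most $\theta$ is not in $I_\gamma$.

For (I3), choose one point of $x\setminus D(\gamma,m)$ for each $m$.

Next we define maps $\pi_n:\lambda\to\mu_n$. We choose $\langle\pi_n(\alpha):n<\theta\rangle$ by recursion on $\alpha<\lambda$, so that for every $j<\lambda$,
$$\pi_n(\alpha)>\sup\pi_n[D(j,n)\cap\alpha]\quad\text{for almost all }n. \tag{3.1}$$
Each supremum is below $\mu_n$, because $\mu_n$ is regular and $\kappa_n<\mu_n$. At stage $\alpha$ there are at most $\lambda$ functions to dominate, so (D) applies. It is essential that (3.1) includes all $j>\alpha$.

Let
$$R(j,n)=\{\alpha\in D(j,n):\pi_n(\beta)<\pi_n(\alpha)\text{ for all }\beta\in D(j,n)\cap\alpha\}.$$
Then $\pi_n$ is strictly increasing on $R(j,n)$. By (3.1), each $\alpha<j$ belongs to $R(j,n)$ for almost all $n$.

**Lemma 2.** *One can assign to every small $z\subseteq\lambda$ a sequence $\langle R^z_n:n<\theta\rangle$ of subsets of $z$ so that:*

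- **(R1)** *$\pi_n$ is injective on $R^z_n$.*
- **(R2)** *Each $\alpha\in z$ belongs to $R^z_n$ for almost all $n$.*
- **(R3)** *If $z\subseteq z'$ are small, then $R^{z'}_n\cap z=R^z_n$ for almost all $n$.*
- **(R4)** *For each $z$ there is $j<\lambda$ such that $R^z_n\in I_j$ for all $n$.*

*Proof.* Compare $\theta$-sequences of subsets of $z$ by inclusion for almost all $n$, and identify sequences that agree for almost all $n$. There are fewer than $\kappa$ such sequences. So a monotone $\lambda$-sequence of them takes some value unboundedly often, and is therefore eventually constant.

The sequence $\langle D(j,n)\cap z:n<\theta\rangle$ increases with $j$. Hence it is constant from some $j_0$ on.

Suppose that $j_0\le j<j'$. For almost all $n$ we have both $D(j,n)\subseteq D(j',n)$ and $D(j,n)\cap z=D(j',n)\cap z$. For these $n$, the definition of $R$ gives
$$R(j',n)\cap z\subseteq R(j,n)\cap z.$$
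So $\langle R(j,n)\cap z:n<\theta\rangle$ decreases with $j\ge j_0$. Hence it is constant from some $j_z$ on.

Put $R^z_n=R(j_z,n)\cap z$. Then (R1) and (R4) are immediate. For (R2), compare with $R(j,n)\cap z$ for some $j$ above $j_z$ and $\alpha$. For (R3), use some $j$ above $j_z$ and $j_{z'}$. ∎

Call a sequence $x=\langle x_n:n<\theta\rangle$ of members of $[\lambda]^{\le\theta}$ *admissible* if there is a small $z$ such that $x_n\subseteq R^z_n$ for almost all $n$.

In that case the same holds for every small $z'\supseteq\bigcup_nx_n$. To see this, apply (R3) to $z\subseteq z\cup z'$ and to $z'\subseteq z\cup z'$. It follows that if $x$ and $x'$ are admissible, then so is any sequence whose $n$th term is $x_n$ or $x'_n$ for each $n$.

## 4. A minimal large sequence

Let $B=\langle B_n:n<\theta\rangle$, where $B_n\subseteq\mu_n$, and let $\gamma<\lambda$. A *$\gamma$-witness for $B$* is an admissible sequence $x$ such that, for almost all $n$,
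$$x_n\notin I_\gamma\qquad\text{and}\qquad\pi_n[x_n]\subseteq B_n .$$
Call $B$ *large* if it has a $\gamma$-witness for every $\gamma<\lambda$. By (I1), it is enough to have witnesses for unboundedly many $\gamma$.

The sequence $\langle\mu_n:n<\theta\rangle$ is large. Indeed, by (R2) the constant sequence $x_n=\{\gamma\}$ is a $\gamma$-witness for it.

**Lemma 3.** *Suppose that $B^s$ is large for each $s\in S$, where $0<|S|\le2^\theta$. Then there is a large $B$ such that, for each $s\in S$, we have $|B_n|\le|B^s_n|$ for almost all $n$.*

*Proof.* For $\gamma<\lambda$ and $s\in S$, choose a $\gamma$-witness $x^{s,\gamma}$ for $B^s$. The set $z_\gamma=\bigcup_{s,n}x^{s,\gamma}_n$ is small. Choose $c_\gamma:S\to\theta$ such that, whenever $n\ge c_\gamma(s)$,
$$x^{s,\gamma}_n\subseteq R^{z_\gamma}_n,\qquad x^{s,\gamma}_n\notin I_\gamma,\qquad\pi_n[x^{s,\gamma}_n]\subseteq B^s_n .$$
There are fewer than $\kappa$ functions from $S$ to $\theta$. So there are a function $c$ and an unbounded $X\subseteq\lambda$ with $c_\gamma=c$ for all $\gamma\in X$.

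For $n\ge\min\operatorname{ran}c$, choose $s(n)$ to minimize $|B^s_n|$ among those $s$ with $c(s)\le n$. Put $B_n=B^{s(n)}_n$. For smaller $n$, put $B_n=\emptyset$. Then $|B_n|\le|B^s_n|$ whenever $n\ge c(s)$.

For $\gamma\in X$, let $x_n=x^{s(n),\gamma}_n$ when $s(n)$ is defined, and $x_n=\emptyset$ otherwise. This sequence is admissible, as shown by $z_\gamma$, and it is a $\gamma$-witness for $B$. So $B$ is large. ∎

Write $B'\prec B$ if $|B'_n|\le|B_n|$ for all $n$, with strict inequality for unboundedly many $n$.

**Lemma 4.** *There is a large $B$ such that no $B'\prec B$ is large.*

*Proof.* Suppose not. We construct large sequences $B^\xi$ for $\xi<(2^\theta)^+$, starting with any large $B^0$. At stage $\xi>0$, apply Lemma 3 to the earlier sequences to obtain a large $B$, and choose a large $B^\xi\prec B$.

For each pair $\xi<\xi'$ there is then an $n$ with $|B^{\xi'}_n|<|B^\xi_n|$. Colour the pair by such an $n$. The Erdős–Rado theorem $(2^\theta)^+\to(\theta^+)^2_\theta$ yields an infinite decreasing sequence of cardinals, a contradiction. ∎

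Fix $B$ as in Lemma 4, and put $\sigma_n=|B_n|$. For each $\gamma<\lambda$, fix a $\gamma$-witness $x^\gamma$ for $B$, and put
$$y^\gamma_n=\pi_n[x^\gamma_n]\cap B_n .$$
Thus $y^\gamma_n=\pi_n[x^\gamma_n]$ for almost all $n$.

**Lemma 5.** *For every cardinal $\nu<\kappa$, we have $\sigma_n>\nu$ for almost all $n$.*

*Proof.* Suppose that $u=\{n:\sigma_n\le\nu\}$ is unbounded in $\theta$. There are fewer than $\kappa$ possibilities for $\langle y^\gamma_n:n\in u\rangle$. So this sequence is the same for all $\gamma$ in some unbounded $X\subseteq\lambda$.

Fix $\beta\in X$. By (R4) and (I1), there is $\gamma\in X$ such that $x^\beta_n\in I_\gamma$ for almost all $n$. Let $z=\bigcup_n(x^\beta_n\cup x^\gamma_n)$.

For all sufficiently large $n\in u$, the sets $x^\beta_n$ and $x^\gamma_n$ are subsets of $R^z_n$ with the same image under $\pi_n$. By (R1) they are equal. This contradicts the fact that $x^\gamma_n\notin I_\gamma$ for almost all $n$. ∎

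The next lemma is where minimality is used. The ordinal $\gamma$ in it does not depend on $z$.

**Lemma 6.** *For each $n$, let $\mathcal G_n$ be a family of at most $\theta$ subsets of $B_n$, each of size less than $\sigma_n$. Then there is $\gamma<\lambda$ such that, for every small $z\subseteq\lambda$, the following holds for almost all $n$:*
$$R^z_n\cap\pi_n^{-1}[G]\in I_\gamma\quad\text{for all }G\in\mathcal G_n .$$

*Proof.* Suppose not. Then for each $\gamma$ there are a small $z_\gamma$, an unbounded $u_\gamma\subseteq\theta$, and sets $G^\gamma_n\in\mathcal G_n$ for $n\in u_\gamma$, such that
$$R^{z_\gamma}_n\cap\pi_n^{-1}[G^\gamma_n]\notin I_\gamma\qquad(n\in u_\gamma).$$
There are at most $2^\theta$ possibilities for $\langle G^\gamma_n:n\in u_\gamma\rangle$. So it equals a fixed $\langle G_n:n\in u\rangle$ for all $\gamma$ in an unbounded $X\subseteq\lambda$.

Let $B'_n=G_n$ for $n\in u$, and $B'_n=B_n$ otherwise. Then $B'\prec B$.

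Let $\gamma\in X$. For $n\in u$, use (I3) to choose $x_n\subseteq R^{z_\gamma}_n\cap\pi_n^{-1}[G_n]$ of size at most $\theta$ with $x_n\notin I_\gamma$. For $n\notin u$, put $x_n=x^\gamma_n$. The sequence $x$ is admissible, by the remark at the end of Section 3, and it is a $\gamma$-witness for $B'$. So $B'$ is large, contrary to the choice of $B$. ∎

## 5. The weak square sequence

We first isolate the property of the cardinals $\sigma_n$ that the construction needs.

**Definition.** A cardinal $\sigma>\theta$ is *layered* if there are an ordinal $\eta$, a map $r:[\sigma]^{\le\theta}\to\eta$, and families $\mathcal G(\zeta)$ for $\zeta<\eta$, satisfying (L1) and (L2) below. Here a set is called *$\zeta$-covered* if it is contained in the union of fewer than $\theta$ members of $\mathcal G(\zeta)$.

- **(L1)** $\mathcal G(\zeta)$ consists of at most $\theta$ subsets of $\sigma$, each of size less than $\sigma$.
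- **(L2)** Every $Y\subseteq[\sigma]^{\le\theta}$ with $|Y|\le\sigma$ is the union of at most $\theta$ subfamilies $Y'$ such that, for every $\zeta<\eta$, the set $\bigcup\{y\in Y':r(y)\le\zeta\}$ is $\zeta$-covered.

Taking $Y=\{y\}$ in (L2) gives:

- **(L3)** If $r(y)\le\zeta<\eta$, then $y$ is $\zeta$-covered.

**Lemma 7.** *Every cardinal $\sigma>\theta$ with $\operatorname{cf}\sigma\ne\theta$ is layered.*

*Proof.* If $\operatorname{cf}\sigma>\theta$, take $\eta=\sigma$ and $\mathcal G(\zeta)=\{\zeta\}$, and let $r(y)$ be the least $\zeta$ with $y\subseteq\zeta$.

If $\operatorname{cf}\sigma<\theta$, take $\eta=1$, and let $\mathcal G(0)$ be a cofinal subset of $\sigma$ of size $\operatorname{cf}\sigma$.

In both cases (L2) holds with the single subfamily $Y'=Y$. ∎

For Theorem A only the first case is needed. There "$\zeta$-covered" simply means "contained in $\zeta$".

**Theorem 8.** *Assume (D), and assume that all sufficiently large cardinals below $\kappa$ are layered. Then $\square^*_\kappa$ holds.*

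*Proof.* By Lemma 5, there is $n_0$ such that $\sigma_n$ is layered for all $n\ge n_0$. For these $n$, transfer a layering of $\sigma_n$ to $B_n$ by a bijection. This gives a map $r_n$ on $[B_n]^{\le\theta}$ and families $\mathcal G_n(\zeta)$ of subsets of $B_n$. At coordinate $n$, "$\zeta$-covered" refers to $\mathcal G_n(\zeta)$. Put
$$g_\gamma(n)=r_n(y^\gamma_n)\qquad(\gamma<\lambda,\ n\ge n_0).$$

**Step 1. Small sets attached to each $\gamma<\lambda$.**

Apply Lemma 6 to the families $\mathcal G_n(g_\gamma(n))$, using empty families for $n<n_0$. Let $h(\gamma)<\lambda$ be the resulting ordinal. By (I1), we may take $h(\gamma)>\gamma$. By (I2), for every $\gamma<\lambda$ and every small $z$, the following holds for almost all $n$:
$$\text{if }w\subseteq R^z_n\text{ and }\pi_n[w]\text{ is }g_\gamma(n)\text{-covered, then }w\in I_{h(\gamma)}. \tag{5.1}$$
Take $z=\bigcup_nx^\gamma_n$ and $w=x^\gamma_n$. Using (L3), we get
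$$x^\gamma_n\in I_{h(\gamma)}\setminus I_\gamma\quad\text{for almost all }n. \tag{5.2}$$

Let $E=\{\gamma<\lambda:h[\gamma]\subseteq\gamma\}$, a club in $\lambda$. If $\beta<\gamma$ are in $E$, then $I_{h(\beta)}\subseteq I_\gamma$. So the families $I_{h(\beta)}\setminus I_\beta$, for $\beta\in E$, are pairwise disjoint. Define
$$K(\gamma,m)=\{\beta\in E:\text{some subset of }D(h(\gamma),m)\text{ belongs to }I_{h(\beta)}\setminus I_\beta\}.$$
By disjointness, $|K(\gamma,m)|\le2^{\kappa_m}<\kappa$. Hence the set
$$L(\gamma,m)=\operatorname{cl}(K(\gamma,m))\cup D(\gamma,m)$$
is small.

**Step 2. Clubs whose initial segments lie in these sets.**

We show that every $\delta\in\operatorname{acc}(E)$ has a club $C_\delta\subseteq E\cap\delta$, of order type $\operatorname{cf}\delta$, such that
$$\text{for each }\gamma\in C_\delta\text{ there is }m\text{ with }C_\delta\cap\gamma\subseteq L(\gamma,m). \tag{5.3}$$

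Let $\rho=\operatorname{cf}\delta$. Since $\kappa$ is singular, $\rho<\kappa$. Choose a club $C\subseteq E\cap\delta$ in $\delta$ of order type $\rho$.

If $\rho\le\theta$, take $C_\delta=C$. For $\gamma\in C$, the set $C\cap\gamma$ has size less than $\theta$, so it is contained in some $D(\gamma,m)$.

Now suppose that $\rho>\theta$. The set
$$z=\bigcup\{x^\gamma_n:\gamma\in C,\ n<\theta\}$$
is small. For each $\gamma\in C$, use admissibility, (5.1) and (5.2) to choose $n(\gamma)\ge n_0$ such that, for all $n\ge n(\gamma)$:

- **(a)** $x^\gamma_n\subseteq R^z_n$, $\ \pi_n[x^\gamma_n]=y^\gamma_n$, and $x^\gamma_n\in I_{h(\gamma)}\setminus I_\gamma$;
- **(b)** statement (5.1) holds for $\gamma$, $z$ and $n$.

Since $\rho>\theta$, there is $n^*$ such that
$$A=\{\beta\in C:n(\beta)\le n^*\}$$
is unbounded in $\delta$. By Lemma 5, we may take $n^*$ so large that $\sigma_n\ge\rho$ for all $n\ge n^*$.

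For each $n\ge n^*$, apply (L2) to $\{y^\beta_n:\beta\in A\}$. Again because $\rho>\theta$, there is an unbounded $A_n\subseteq A$ such that the sets $y^\beta_n$, for $\beta\in A_n$, all lie in one of the resulting subfamilies. Thus, for every $\zeta$,
$$\bigcup\{y^\beta_n:\beta\in A_n,\ g_\beta(n)\le\zeta\}\text{ is }\zeta\text{-covered}. \tag{5.4}$$
(When $\kappa=\aleph_\omega$, one can take $A_n=A$.)

*Claim. If $\gamma\in C$ and $n\ge\max(n^*,n(\gamma))$, then $A_n\cap\gamma\subseteq K(\gamma,m)$ for some $m$.*

At this coordinate $n$, both (a) and (b) hold for $\gamma$ and for every $\beta\in A_n$.

First we show that $g_\beta(n)<g_\gamma(n)$ for all $\beta\in A_n\cap\gamma$. Suppose instead that $g_\gamma(n)\le g_\beta(n)$. By (L3), the set $\pi_n[x^\gamma_n]=y^\gamma_n$ is $g_\beta(n)$-covered. Since $x^\gamma_n\subseteq R^z_n$, clause (b) for $\beta$ gives
$$x^\gamma_n\in I_{h(\beta)}\subseteq I_\gamma .$$
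This contradicts (a) for $\gamma$.

Now put $w=\bigcup\{x^\beta_n:\beta\in A_n\cap\gamma\}$. By (a), $w\subseteq R^z_n$. By the preceding paragraph and (5.4), the set $\pi_n[w]$ is $g_\gamma(n)$-covered. So clause (b) for $\gamma$ gives an $m$ with $w\subseteq D(h(\gamma),m)$.

For each $\beta\in A_n\cap\gamma$, the set $x^\beta_n$ is therefore a subset of $D(h(\gamma),m)$. By (a), it belongs to $I_{h(\beta)}\setminus I_\beta$. Hence $\beta\in K(\gamma,m)$, and the claim is proved.

Let
$$C_\delta=\bigcap_{n^*\le n<\theta}\operatorname{acc}(A_n).$$
This is a club in $\delta$, because $\rho>\theta$. It is contained in $C$, so it has order type $\rho$. Given $\gamma\in C_\delta$, take $n$ and $m$ as in the claim. Then
$$C_\delta\cap\gamma\subseteq\operatorname{cl}(A_n\cap\gamma)\subseteq L(\gamma,m).$$
This proves (5.3).

**Step 3. Counting initial segments.**

For $\gamma\in\operatorname{acc}(E)$, put
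$$\mathcal D_\gamma=\{C_\gamma\}\cup\{C_\delta\cap\gamma:\delta\in\operatorname{acc}(E),\ \gamma\in\operatorname{acc}(C_\delta)\}.$$
Each member of $\mathcal D_\gamma$ is a club in $\gamma$, is contained in $E$, and has order type less than $\kappa$. If $c\in\mathcal D_\gamma$ and $\beta\in\operatorname{acc}(c)$, then $c\cap\beta\in\mathcal D_\beta$.

The sets $L(\gamma,m)$ do not depend on $\delta$. So (5.3) gives
$$|\mathcal D_\gamma|\le1+\sum_{m<\theta}2^{|L(\gamma,m)|}\le\kappa .$$

Let $e:\lambda\to E$ be the increasing enumeration of $E$, which is continuous. For limit $\alpha<\lambda$, put
$$\mathcal C_\alpha=\{e^{-1}[c]:c\in\mathcal D_{e(\alpha)}\}.$$
These families form a $\square^*_\kappa$-sequence. ∎

**Proof of Theorems A and B.** Suppose that SCH fails at $\kappa=\aleph_{\alpha+\theta}$. Then $\operatorname{cf}\kappa=\theta<\kappa$ and $\alpha+\theta<\kappa$. So $\kappa<\aleph_\kappa$, and Lemma 1 gives (D).

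Let $\sigma$ be a cardinal with $\max(\aleph_\alpha,\theta)<\sigma<\kappa$. Then $\sigma=\aleph_{\alpha+\xi}$ for some $0<\xi<\theta$. Hence $\sigma$ is either a successor cardinal above $\theta$ or has cofinality less than $\theta$. By Lemma 7, $\sigma$ is layered. Theorem 8 now gives $\square^*_\kappa$.

Theorem A is the case $\alpha=0$, $\theta=\omega$. ∎

## 6. The compactness theorem

For Theorem C it remains to treat cardinals of cofinality $\theta$.

**Lemma 9.** *Suppose that $\sigma>\theta=\operatorname{cf}\sigma$, that $\sigma^\theta=\sigma^+$, and that $\square^*_\sigma$ holds. Then $\sigma$ is layered.*

*Proof.* Fix an increasing sequence $\langle\tau_m:m<\theta\rangle$ of infinite cardinals cofinal in $\sigma$. Fix a $\square^*_\sigma$-sequence $\langle\mathcal C_\xi\rangle$, and choose $c_\xi\in\mathcal C_\xi$ for each limit $\xi<\sigma^+$. Put $c_0=\emptyset$ and $c_{\xi+1}=\{\xi\}$.

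For fixed $\zeta<\sigma^+$, there are at most $\sigma$ sets of the form $c_\xi\cap\zeta$. Indeed, each is either finite, or the union of a finite subset of $\zeta$ with a member of some $\mathcal C_\varepsilon$, where $\varepsilon\le\zeta$.

We use a standard recursion in the style of Todorčević's walks on ordinals. Define $T(\xi,m)\subseteq\xi$ by
$$T(\xi,m)=\begin{cases}W(c_\xi,m)&\text{if }|c_\xi|\le\tau_m,\\ \emptyset&\text{otherwise,}\end{cases}$$
where
$$W(c,m)=c\cup\bigcup_{\beta\in c}\bigl(T(\beta,m)\setminus\sup(c\cap\beta)\bigr).$$
By induction on $\xi$, we have $|T(\xi,m)|\le\tau_m$.

Also by induction, each $\alpha<\xi$ belongs to $T(\xi,m)$ for almost all $m$. To see this, let $\beta=\min(c_\xi\setminus\alpha)$. Either $\alpha=\beta\in c_\xi$, or $\sup(c_\xi\cap\beta)\le\alpha<\beta$ and the induction hypothesis applies to $\beta$.

*Claim. For each $\zeta<\sigma^+$, there are at most $\sigma$ sets of the form $T(\xi,m)\cap\zeta$.*

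Start with the sets $T(\xi,m)$ for $\xi\le\zeta$ and the sets $W(c_\xi\cap\zeta,m)$ for $\xi<\sigma^+$, where $m<\theta$. Close this family under finite unions and under the operations $X\mapsto X\setminus\varepsilon$ for $\varepsilon\le\zeta$. The resulting family $\mathcal T$ has size at most $\sigma$.

We show by induction on $\xi$ that $T(\xi,m)\cap\zeta\in\mathcal T$. Only the case $\xi>\zeta$ and $|c_\xi|\le\tau_m$ needs an argument. Let $\beta=\min(c_\xi\setminus\zeta)$. Members of $c_\xi$ above $\beta$ contribute nothing below $\zeta$, so
$$T(\xi,m)\cap\zeta=W(c_\xi\cap\zeta,m)\cup\bigl((T(\beta,m)\cap\zeta)\setminus\sup(c_\xi\cap\zeta)\bigr).$$
The right side is in $\mathcal T$ by the induction hypothesis. This proves the claim.

Let $\eta=\sigma^+$, and let $r:[\sigma]^{\le\theta}\to\sigma^+$ be a bijection. Fix $\zeta<\sigma^+$, and consider the sets
$$U(\xi,m,\zeta)=\bigcup\{y:r(y)\in T(\xi,m)\cap(\zeta+1)\}\qquad(\xi<\sigma^+,\ m<\theta).$$
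Each has size at most $\tau_m\cdot\theta<\sigma$. By the claim, there are at most $\sigma$ of them. List them as $\langle U_i:i<\sigma\rangle$, allowing repetitions. Let $\mathcal G(\zeta)$ consist of the sets
$$\bigcup\{U_i:i<\tau_n,\ |U_i|\le\tau_n\}\qquad(n<\theta).$$
Then (L1) holds, and every $U(\xi,m,\zeta)$ is contained in a single member of $\mathcal G(\zeta)$.

For (L2), let $Y\subseteq[\sigma]^{\le\theta}$ have size at most $\sigma$. Choose $\xi<\sigma^+$ with $r[Y]\subseteq\xi$. Then $Y$ is the union of the families
$$Y_m=\{y\in Y:r(y)\in T(\xi,m)\}\qquad(m<\theta).$$
For every $\zeta$, the set $\bigcup\{y\in Y_m:r(y)\le\zeta\}$ is contained in $U(\xi,m,\zeta)$. So it is $\zeta$-covered. ∎

**Proof of Theorem C.** Lemma 1 gives (D). By Lemmas 7 and 9, all sufficiently large cardinals below $\kappa$ are layered. Apply Theorem 8. ∎

The assumption $\kappa<\aleph_\kappa$ was used only to obtain (D). So Theorem C also holds at any singular strong limit fixed point of the aleph function that satisfies (D).
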